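\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\mathcal G}
\newcommand{\Maj}{\mathsf{Maj}}
\newcommand{\Thr}{\mathsf{Thr}}
\DeclareMathOperator{\Size}{Size}

\title{The Complexity of Majority in Monotone Depth-Three Circuits\\ with Arbitrary Bottom Fan-in}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

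\begin{abstract}
Gurumukhani, Kleber, Paturi, Rosin, Saks, and Talebanfard (arXiv'26) bounded the number of weight-$t$ assignments that a $3$-CNF can accept while rejecting all lighter ones, and deduced that negations do not help $\Sigma_3^3$ circuits compute Majority. For larger bottom fan-in $k$ they left the monotone complexity open, and suggested that it might be $2^{\Omega(n\log k/k)}$. In this work we solve the counting problem for every width and every threshold, up to an absolute constant in the exponent. We construct a \emph{monotone} $k$-CNF that accepts a $2^{-O((n-t)/k)}$ fraction of the assignments of weight $t$ and no lighter assignment. For $t\ge n/k$ this matches the upper bound for arbitrary $k$-CNFs. Consequently, the monotone $\Sigma_3^k$ complexity of Majority is $2^{\Theta(n/k)}$ up to a factor $O(n)$, and Majority has monotone depth-three circuits of size $2^{O(\sqrt n)}$. The latter bound is optimal and improves the bound $2^{O(\sqrt{n\log n})}$ from 1984. The construction has two parts:
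\begin{enumerate}
\item \emph{Counting with constant error.} Every set has a small subset that certifies its size to within an additive constant, relative to a family containing half of all sets.
\item \emph{Removing the error.} Congruence conditions along a binary tree turn these approximate certificates into exact ones.
\end{enumerate}
In hypergraph terms, a $K_{m+1}^{(k)}$-free $k$-graph can contain a $2^{-O(m/k)}$ fraction of all possible copies of $K_m^{(k)}$. This gives the correct order of the exponent in a generalized Tur\'an problem.
\end{abstract}

\section{Introduction}

Parity and Majority both require depth-three circuits of size $2^{\Omega(\sqrt n)}$ \cite{Has86,HJP95}. For Parity, splitting the input into blocks gives a matching upper bound. For Majority, the same idea gives a monotone circuit of size $2^{O(\sqrt{n\log n})}$ \cite{KPPY84,Bop84}. The logarithm appears because the circuit has to guess the weight of every block.

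Lecomte and Ramakrishnan \cite{LR26} recently removed this logarithm for general circuits. (An earlier claim of the same bound \cite{Wol06} has a gap; see \cite{GKP24}.) Their circuit tests that shifted block weights are pairwise distinct modulo an integer, and this test relies on negations. For monotone circuits the gap has remained as it was.

\begin{problem}\label{prob:unrestricted}
Does Majority have monotone depth-three circuits of size $2^{O(\sqrt n)}$?
\end{problem}

\paragraph*{Bounded bottom fan-in.}
A $\Sigma_3^k$ circuit is an OR of $k$-CNFs. Let $\Size_3^k(f)$ be the least number of $k$-CNFs whose OR is $f$, and let $\Size_3^{+k}(f)$ be the same quantity for monotone $k$-CNFs. For threshold functions, both are governed by a counting problem \cite{GKP24,GPPST24}. A CNF is \emph{$t$-threshold} if it rejects every assignment of Hamming weight below $t$. Let $S(n,t,k)$ be the largest number of weight-$t$ assignments accepted by a $t$-threshold $k$-CNF on $n$ variables, and let $S^+(n,t,k)$ be the maximum over monotone formulas.

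Both numbers equal $k^t$ when $t\le n/k$ \cite{Wol06,GKP24}, and both are known for $k=2$ \cite{GKP24}. The main theorem of Gurumukhani, Kleber, Paturi, Rosin, Saks, and Talebanfard \cite{GKPRST26} states that
\begin{equation}\label{eq:source}
S(n,t,3)\le 2^t(3/2)^{(n-t)/2}.
\end{equation}
A monotone formula attains this bound when $t=n/2$ and $4\mid n$. Hence $\Size_3^3(\Maj_n)$ and $\Size_3^{+3}(\Maj_n)$ both equal $(2/6^{1/4})^n$ up to polynomial factors.

\paragraph*{The monotone question for larger width.}
The extremal formulas of \cite{GKPRST26} are built from small blocks on disjoint sets of variables. For general $k$, disjoint cliques give $\Size_3^{+k}(\Maj_n)\le \mathrm{poly}(n)\,2^{O(n\log k/k)}$ \cite{GKP24}, and Amano \cite{Ama23} found a better block for $k=4$. With negations, \cite{LR26} gives the exponent $O(n/k)$. The authors of \cite{GKPRST26} pose the following problem and suggest, without conjecturing it, that the factor $\log k$ may be necessary.

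\begin{problem}\label{prob:bounded}
How does $\Size_3^{+k}(\Maj_n)$ depend on $k$? Is it $2^{\Omega(n\log k/k)}$?
\end{problem}

\paragraph*{The generalized hypergraph Tur\'an problem.}
Put $m=n-t$. For $m\ge k$, the number $S^+(n,t,k)$ is the largest number of copies of $K_m^{(k)}$ in a $K_{m+1}^{(k)}$-free $k$-graph on $n$ vertices. Bodn\'ar \cite{Bod23} proved that, as $n\to\infty$, the density of such copies is at most $e^{-(m+1-k)/k}$. The construction he compares this with again comes from disjoint cliques, and it loses a factor $\log k$ in the exponent.

\subsection{Our Results}

Our main theorem extends threshold counting from width three to all widths and all thresholds. At this generality we determine the exponent up to an absolute constant, and monotone formulas are again optimal.

\begin{theorem}[Threshold counting for $k$-CNFs]\label{thm:main}
There is an absolute constant $C$ such that for all integers $k\ge2$ and $0\le t\le n$,
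\[
S^+(n,t,k)\ \ge\ 2^{-C(n-t)/k}\binom nt .
\]
If $t\ge n/k$, then $S(n,t,k)\le 2^{-\lfloor (n-t)/(2k)\rfloor}\binom nt$.
\end{theorem}

The new part is the lower bound. The upper bound is the restriction argument of H\aa stad, Jukna, and Pudl\'ak \cite{HJP95}, included for completeness. Let $\Thr_{n,t}$ be the function that accepts the inputs of weight at least $t$, so that $\Maj_n=\Thr_{n,\lceil n/2\rceil}$.

\begin{corollary}\label{cor:circuit}
For $k\ge 2$, $n\ge1$ and $n/k\le t\le n$,
\[
2^{\lfloor (n-t)/(2k)\rfloor}\le \Size_3^k(\Thr_{n,t})\le\Size_3^{+k}(\Thr_{n,t})\le 2n\cdot 2^{C(n-t)/k}.
\]
In particular, $\Size_3^{+k}(\Maj_n)=2^{\Theta(n/k)}$ uniformly for $2\le k\le n/\log n$.
\end{corollary}

So the bound suggested in Problem~\ref{prob:bounded} is false. Our formulas also have few clauses, which answers Problem~\ref{prob:unrestricted}.

\begin{theorem}[Monotone depth-three circuits]\label{thm:sqrt}
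Every threshold function on $n$ variables has a monotone OR-AND-OR circuit with $2^{O(\sqrt n)}$ gates. Hence the monotone depth-three complexity of Majority is $2^{\Theta(\sqrt n)}$.
\end{theorem}

Finally, we match Bodn\'ar's bound up to the constant in the exponent when $m\ge 2k$.

\begin{corollary}\label{cor:turan}
For $2\le k\le m\le n$, some $K_{m+1}^{(k)}$-free $k$-graph on $n$ vertices has at least $2^{-Cm/k}\binom nm$ copies of $K_m^{(k)}$.
\end{corollary}

Our constant $C$ is large and we have not optimized it. For $k=3$ and $t\le n/2$, the bound \eqref{eq:source} remains the more precise statement.

\subsection{Our Techniques}

\paragraph*{Certificates.}
We identify an assignment with its set of zeros. We want a large family $\G$ of $m$-sets such that every $(m+1)$-set $Z$ has a small subset $E$ lying in no member of $\G$. The sets $E$ are then the clauses. In the terminology of \cite{HJP95}, we are building a family without $k$-limits on one side. As an intermediate goal, we only ask that members containing $E$ have size at least $|Z|-\sigma$, and we call $\sigma$ the \emph{slack}.

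\paragraph*{Constant slack.}
Give all subsets of one fixed size independent random labels. The smallest label inside $Z$ estimates $|Z|$, as in Cohen's size estimation method \cite{Coh97}, and the subset carrying it is a certificate with constant slack. This works only for typical $Z$, whereas a threshold formula must reject \emph{every} light assignment.

We handle the other sets according to their distance $d$ from the family. Randomly shifted rounding gives small certificates whose slack is a constant plus a small multiple of $d$. On the other hand, a set at distance $d$, taken in full, certifies $d$ \emph{more} than its own size. So we split the variables into parts, take the farthest part in full, and let its surplus pay for the slack of all the others.

\paragraph*{Exact counting.}
Once the slack is constant, it is enough to know the weight of each block modulo a constant. We impose such congruences at the nodes of a binary tree. The moduli grow with the height, but the nodes become fewer so quickly that the total cost is $O(1)$ bits per leaf.

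Random shifts of block weights also appear in \cite{LR26}, where they serve a different test. The plan of repairing the failures of a random covering was inspired by Pikhurko's construction of Tur\'an systems \cite{Pik25}. We use no results from these two papers.

\section{CNFs and Certificates}

All ground sets are finite. The \emph{zero set} of an assignment is the set of variables it sets to $0$.

\begin{definition}[Certificates]
Let $\G$ be a family of subsets of $V$, and let $Z\subseteq V$. A set $E\subseteq Z$ is a \emph{certificate for $Z$ with slack $\sigma$} if every $G\in\G$ with $E\subseteq G$ satisfies $|G|\ge |Z|-\sigma$.
\end{definition}

A certificate stays valid when $\G$ is replaced by a subfamily. A subset of $Z$ that lies in no member of $\G$ is a certificate with any slack.

\begin{definition}[Distance]
The \emph{distance} of $Z$ from $\G$ is $\min\{|G|-|Z| : Z\subseteq G\in\G\}$. It is infinite if no member contains $Z$.
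\end{definition}

\begin{definition}[Random families]
For a real $m>0$, an \emph{$(m,p)$-family} on $V$ is a random family $\G$ of subsets of $V$ of size at most $m$, such that $\Pr[G\in\G]\ge p$ for each fixed $G\subseteq V$ with $|G|\le m$.
\end{definition}

Statements about certificates for a random family are meant to hold in every outcome. In a \emph{random partition} $V=V_1\cup\dots\cup V_L$, each element chooses its part uniformly and independently. We then write $Y_i=Y\cap V_i$ for $Y\subseteq V$.

We use two standard tail bounds. By Hoeffding's inequality, a sum of $N$ independent $[0,1]$-valued variables exceeds its mean by more than $\lambda$ with probability at most $e^{-2\lambda^2/N}$, and likewise for the lower tail. By Chernoff's inequality, a binomial variable with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$.

\subsection{Circuits and Certificates}

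\begin{fact}\label{fact:cnf}
Let $|V|=n$, and let $\G$ be a family of $m$-subsets of $V$. Suppose that every $(m+1)$-set $Z$ has a certificate $E_Z$ with slack $0$. Then $\bigwedge_{Z}\bigvee_{v\in E_Z}x_v$ is a monotone $(n-m)$-threshold CNF, and it accepts every assignment whose zero set is in $\G$.
\end{fact}

\begin{proof}
If an assignment has more than $m$ zeros, its zero set contains some $(m+1)$-set $Z$, so it falsifies the clause of $Z$. No member of $\G$ contains any $E_Z$, since it would then have at least $m+1$ elements.
\end{proof}

The next fact is the usual covering argument; see \cite{GKP24}.

\begin{fact}\label{fact:cover}
Suppose that a random monotone $t$-threshold CNF on $n\ge1$ variables accepts each weight-$t$ assignment with probability at least $p$. Then $\Thr_{n,t}$ is the OR of $\lceil n/p\rceil$ of its outcomes.
\end{fact}

\begin{proof}
Take $\lceil n/p\rceil$ independent samples. They miss some weight-$t$ assignment with probability at most $2^ne^{-n}<1$. If they miss none, their OR accepts all heavier assignments by monotonicity, and it accepts no lighter one.
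\end{proof}

\section{Constructions for Approximate Counting}

We begin with two building blocks. Here and below, $V$ is an arbitrary ground set and $q\ge2$ is an integer. Certificates will have size $O(m/q)$.

\subsection{Smallest labels}

The first block has small slack, but it certifies only members of the family.

\begin{lemma}\label{lem:labels}
Let $m\ge q$ and $0<\eta<1/2$. There is an $(m,1-2\eta)$-family in which every member has a certificate of size at most $2m/q$ with slack $2q\ln(1/\eta)$.
\end{lemma}

\begin{proof}
Put $u=\lceil m/q\rceil\le 2m/q$. Give each $u$-subset of $V$ an independent exponential label of mean $1$. For $|G|\ge u$, let $\xi(G)$ be the smallest label of a $u$-subset of $G$. Then $\binom{|G|}{u}\xi(G)$ is exponential of mean $1$. Let $\G$ consist of the sets $G$ with $|G|\le m$ such that either $|G|<u$ or
\[
\eta\le\binom{|G|}{u}\xi(G)\le 1/\eta .
\]
A fixed set of size at most $m$ is excluded with probability at most $\eta+e^{-1/\eta}\le2\eta$.

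Let $Z\in\G$. If $|Z|<u$, take $E=Z$. Otherwise let $E$ be a $u$-subset of $Z$ with label $\xi(Z)$. Suppose that $E\subseteq G\in\G$ and $|G|<|Z|$. Then $\xi(G)\le\xi(Z)$, so
\[
\eta^{-2}\ \ge\ \binom{|Z|}{u}\Big/\binom{|G|}{u}
=\prod_{z=|G|+1}^{|Z|}\Bigl(1-\frac uz\Bigr)^{-1}\ \ge\ e^{(|Z|-|G|)/q}.
\]
The last step uses $u/z\ge u/m\ge1/q$. Taking logarithms gives the claim.
\end{proof}

\subsection{The heaviest part}

The second block certifies all sets, but its slack is large.

\begin{lemma}\label{lem:coarse}
Let $m\ge q$. There is an $(m,1-qm^{-4})$-family for which every $Z$ with $|Z|\le m$ has a certificate of size at most $2m/q$ with slack $q\sqrt{2m\ln m}$.
\end{lemma}

\begin{proof}
Take a random partition into $q$ parts. Let $\G$ consist of the sets $G$ with $|G|\le m$ and $|G_i|\le |G|/q+\sqrt{2m\ln m}$ for all $i$. By Hoeffding's inequality, each of these $q$ conditions fails with probability at most $m^{-4}$.

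Given $Z$, choose $i$ with $|Z_i|\ge|Z|/q$, and let $E$ consist of $\lceil |Z|/q\rceil$ elements of $Z_i$. If $E\subseteq G\in\G$, then $|Z|/q\le|G_i|\le |G|/q+\sqrt{2m\ln m}$.
\end{proof}

\section{Certificates with Constant Slack}

In this section we certify all sets, with a slack that depends only on $q$. Throughout, $q\ge q_0$, where $q_0\ge44$ is a sufficiently large absolute integer constant.

\subsection{Sets near the family}

We apply Lemma~\ref{lem:labels} to many parts separately. A set close to the family agrees with a member on most parts, and the remaining parts can be taken in full. Rounding keeps the slacks of the parts from adding up.

\begin{lemma}\label{lem:near}
Let $r$ be an integer with $q^8\le r\le m^{2/3}$. There is an $(m,1-1/r)$-family for which every set at distance at most $r$ has a certificate of size at most $10m/q$ with slack $r/(2q)$.
\end{lemma}

\begin{proof}
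Set
\[
L=qr,\qquad \delta=\lceil 6q\ln L\rceil,\qquad \Delta=q\delta,\qquad \lambda=\sqrt{3L\ln L}.
\]
Since $q\le r^{1/8}$, we have $\lambda=O(r^{9/16}\sqrt{\ln r})$, $\Delta=O(r^{1/4}\ln r)$, $q\Delta\lambda=O(r^{15/16}\ln^{3/2}r)$ and $m/L\ge r^{3/8}$. As $r\ge q_0^8$ is large, it follows that
\begin{equation}\label{eq:params}
\lambda\le r,\qquad 2\Delta\le L,\qquad \Delta\lambda\le \frac r{2q},\qquad \frac mL\ge\max\{q,\,9\ln L\}.
\end{equation}

\emph{The family.}
Take a random partition into $L$ parts. On each $V_i$, take a $(2m/L,\,1-2L^{-3})$-family $\G_i$ from Lemma~\ref{lem:labels} with $\eta=L^{-3}$. Its members have certificates of size at most $4m/(qL)$ with slack $\delta$. Choose independent uniform offsets $o_1,\dots,o_L\in\{0,\dots,\Delta-1\}$. For $Y\subseteq V$ and a shift $s\in\{0,\dots,\Delta-1\}$, define
\[
\rho_{i,s}(Y)=(|Y_i|+o_i+s)\bmod\Delta\ \in\{0,\dots,\Delta-1\}.
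\]
Let $\G$ consist of the sets $G$ with $|G|\le m$ such that
\begin{enumerate}
\item[(a)] $G_i\in\G_i$ for every $i$;
\item[(b)] for every $s$, \ $\sum_i\rho_{i,s}(G)\ge L(\Delta-1)/2-\Delta\lambda$;
\item[(c)] for every $s$, at most $r+\lambda$ indices $i$ have $\rho_{i,s}(G)<\delta$.
\end{enumerate}

Fix $G$ with $|G|\le m$. By Chernoff's inequality, some $|G_i|$ exceeds $2m/L$ with probability at most $Le^{-m/(3L)}\le L^{-2}$. Hence (a) fails with probability at most $3L^{-2}$. For a fixed partition and a fixed $s$, the numbers $\rho_{i,s}(G)$ are independent and uniform, and the expected number of them below $\delta$ is $L/q=r$. By Hoeffding's inequality, (b) or (c) fails with probability at most $2\Delta e^{-2\lambda^2/L}=2\Delta L^{-6}\le L^{-2}$. So $G$ is excluded with probability at most $4L^{-2}\le1/r$.

\emph{The certificate.}
Let $Z\subseteq H\in\G$ with $|H|-|Z|\le r$. As $s$ varies, each $\rho_{i,s}(Z)$ takes every value once. So we can fix $s$ with
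\begin{equation}\label{eq:shift}
\sum_i\rho_{i,s}(Z)\le L(\Delta-1)/2 .
\end{equation}
Let $I$ be the set of indices $i$ such that $Z_i\ne H_i$ or $\rho_{i,s}(H)<\delta$. By (c) and \eqref{eq:params}, $|I|\le3r$. For $i\in I$, put $E_i=Z_i$, which has size at most $|H_i|\le2m/L$. For $i\notin I$ we have $Z_i=H_i\in\G_i$, and we let $E_i$ be its certificate with respect to $\G_i$. The union $E$ of these sets has size at most
\[
3r\cdot\frac{2m}{L}+L\cdot\frac{4m}{qL}=\frac{10m}{q}.
\]

\emph{The slack.}
Let $E\subseteq G\in\G$. For $i\in I$ we have $|G_i|\ge|Z_i|$. For $i\notin I$ we have $|G_i|\ge|Z_i|-\delta$ and $\rho_{i,s}(Z)\ge\delta$. In both cases,
\[
|G_i|\ge|Z_i|-\rho_{i,s}(Z).
\]
The right side is congruent to $-o_i-s$ modulo $\Delta$. The largest integer in this residue class that is at most $|G_i|$ is $|G_i|-\rho_{i,s}(G)$. Therefore
\[
|G_i|-\rho_{i,s}(G)\ge|Z_i|-\rho_{i,s}(Z).
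\]
Summing over $i$ and using (b), \eqref{eq:shift} and \eqref{eq:params}, we get $|G|\ge|Z|-\Delta\lambda\ge|Z|-r/(2q)$.
\end{proof}

\subsection{Sets at finite distance}

The failure probabilities in Lemma~\ref{lem:near} are summable when $r$ grows geometrically, so one family can serve all distances.

\begin{lemma}\label{lem:distance}
For every $m>0$ there is an $(m,1-q^{-2})$-family for which every set at finite distance $d$ has a certificate of size at most $10m/q$ with slack $q^{16}+d/q$.
\end{lemma}

\begin{proof}
A set at finite distance has size at most $m$. So if $m\le q^{16}$, we can take all sets of size at most $m$ and use empty certificates.

Let $m>q^{16}$, and let $R$ be the set of integers $2^jq^8\le m^{2/3}$ with $j\ge0$. Intersect the family of Lemma~\ref{lem:coarse} with the families of Lemma~\ref{lem:near} for all $r\in R$. A fixed set of size at most $m$ is excluded with probability at most $qm^{-4}+2q^{-8}\le q^{-2}$.

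Let $Z$ be at distance $d<\infty$ from the intersection. Then $Z$ is at distance at most $d$ from each of the intersected families. If $d\le\max R$, take the least $r\in R$ with $r\ge d$. Then $r\le q^8+2d$, and Lemma~\ref{lem:near} gives slack $r/(2q)\le q^7+d/q$.

If $d>\max R$, then $d>m^{2/3}/2$, and we use Lemma~\ref{lem:coarse}. Since $q^2<m^{1/8}$ and $m$ is large, its slack satisfies $q\sqrt{2m\ln m}\le m^{2/3}/(2q)<d/q$.
\end{proof}

\subsection{Arbitrary sets}

We now cancel the term $d/q$ by taking the farthest of $q$ parts in full.

\begin{proposition}\label{prop:constant}
For every $m>0$ there is an $(m,1/2)$-family for which every $Z$ with $|Z|\le m$ has a certificate of size at most $22m/q$ with slack $q^{17}$.
\end{proposition}

\begin{proof}
If $m\le q^{17}$, take all sets of size at most $m$ and use empty certificates. Otherwise take a random partition into $q$ parts. On each $V_i$, take a $(2m/q,\,1-q^{-2})$-family $\G_i$ from Lemma~\ref{lem:distance}. Let $\G$ consist of the sets $G$ with $|G|\le m$ and $G_i\in\G_i$ for all $i$. A fixed set of size at most $m$ is excluded with probability at most $q(e^{-m/(3q)}+q^{-2})\le1/2$.

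Given $Z$, let $d_i$ be the distance of $Z_i$ from $\G_i$. Suppose first that some $d_i$ is infinite. Let $E=Z_i$ if $|Z_i|\le2m/q$, and otherwise let $E$ consist of $\lfloor2m/q\rfloor+1$ elements of $Z_i$. Then $|E|\le3m/q$, and no member of $\G$ contains $E$.

Now suppose that all $d_i$ are finite, and relabel the parts so that $d=d_1$ is the largest. Let $E$ be the union of $Z_1$ and the certificates of $Z_2,\dots,Z_q$ from Lemma~\ref{lem:distance}. Then
\[
|E|\le \frac{2m}q+q\cdot\frac{20m}{q^2}=\frac{22m}q .
\]
Let $E\subseteq G\in\G$. Since $Z_1\subseteq G_1\in\G_1$, the definition of distance gives $|G_1|\ge|Z_1|+d$. For $i\ge2$ we have $|G_i|\ge|Z_i|-q^{16}-d/q$. Adding these inequalities gives $|G|\ge|Z|-q^{17}$.
\end{proof}

\section{Main Theorem}

We first remove the slack, and then derive the results stated in the introduction.

\subsection{Exact certificates on a tree}

Let $V$ be partitioned into $2^J$ possibly empty sets, which we regard as the leaves of a complete binary tree. We identify each node with the union of the leaves below it. Leaves have height $0$ and the root has height $J$. Fix a real number $b\ge1$.

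\begin{definition}
A set is \emph{light} if it has at most $b$ elements in each leaf. A set is \emph{thin} if there is a leaf $\ell$ such that the set has at most $b+1$ elements in $\ell$ and, for each $0\le j<J$, at most $b/2^{j+1}$ elements in the sibling of the height-$j$ ancestor of $\ell$.
\end{definition}

The leaf $\ell$ and these siblings partition $V$, so a thin set has at most $2b+1$ elements.

\begin{proposition}\label{prop:tree}
There is an absolute constant $C_1$ and a random family $\G$ of light sets such that each light set belongs to $\G$ with probability at least $2^{-C_12^J}$, and every $Z\subseteq V$ has a thin certificate with slack $0$.
\end{proposition}

\begin{proof}
Put $q_j=4^jq_0$ and $\sigma_j=q_j^{17}$. For each node $U$ of height $j<J$, independently choose
\begin{itemize}
\item a $(2^jb,1/2)$-family $\G_U$ on $U$, from Proposition~\ref{prop:constant} with $q=q_j$;
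\item a uniform residue $c_U$ modulo $2\sigma_j$.
\end{itemize}
The certificates for $\G_U$ have slack $\sigma_j$ and size at most $22\cdot2^jb/q_j\le b/2^{j+1}$. Let $\G$ consist of the light sets $G$ such that, for every such node $U$,
\[
G\cap U\in\G_U\qquad\text{and}\qquad |G\cap U|\equiv c_U\pmod{2\sigma_j}.
\]
A light set has at most $2^jb$ elements in $U$, so it meets these two conditions with probability at least $1/(4\sigma_j)$. There are $2^{J-j}$ nodes of height $j$. The probability bound therefore holds with
\[
C_1=\sum_{j\ge0}2^{-j}\log_2(4\sigma_j)<\infty .
\]

If $Z$ is not light, take $\lfloor b\rfloor+1$ of its elements from one leaf. This set is thin and lies in no member of $\G$.

Let $Z$ be light. We show by induction on the height that for each node $U$ there is a set $E\subseteq Z\cap U$, thin with respect to the subtree at $U$, such that
\[
E\subseteq G\in\G\quad\Longrightarrow\quad|G\cap U|\ge|Z\cap U|.
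\]
For a leaf, take $E=Z\cap U$. Now let $U$ have children $U_1,U_2$ of height $j$. Write $\sigma=\sigma_j$ and $z_i=|Z\cap U_i|$. Define $e_i\in\{0,\dots,2\sigma-1\}$ by $z_i+e_i\equiv c_{U_i}\pmod{2\sigma}$, and order the children so that $e_1\ge e_2$. Let $E$ be the union of the set given by induction for $U_1$ and the certificate of $Z\cap U_2$ with respect to $\G_{U_2}$. This set is thin.

Let $E\subseteq G\in\G$, and put $g_i=|G\cap U_i|$. Then $g_1\ge z_1$ and $g_2\ge z_2-\sigma$. Also $g_i\equiv z_i+e_i\pmod{2\sigma}$, so $g_1\ge z_1+e_1$. There are two cases.
\begin{itemize}
\item If $e_1\ge\sigma$, then $g_1+g_2\ge(z_1+\sigma)+(z_2-\sigma)=z_1+z_2$.
\item If $e_1<\sigma$, then $e_2<\sigma$, so $g_2\ge z_2-\sigma>z_2+e_2-2\sigma$. The congruence forces $g_2\ge z_2+e_2$, and again $g_1+g_2\ge z_1+z_2$.
\end{itemize}
This completes the induction. At the root we obtain the required certificate.
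\end{proof}

\subsection{Proof of the Main Theorem}

Let $V$ be the set of $n$ variables, and put $m=n-t$.

\begin{proposition}\label{prop:random}
There is an absolute constant $C$ such that, for all $k\ge2$ and $0\le t\le n$, some random monotone $t$-threshold $k$-CNF accepts each weight-$t$ assignment with probability at least $2^{-Cm/k}$.
\end{proposition}

\begin{proof}
If $k>m$, take all monotone clauses of width $m+1$. This formula computes $\Thr_{n,t}$.

Next let $k\le m$ and $k\le1000$. Take a random partition into $m$ parts, and include the clause $x\vee y$ for all distinct $x,y$ in the same part. Every satisfying assignment has at most $m$ zeros. A fixed assignment with $m$ zeros is accepted with probability $m!/m^m\ge e^{-m}\ge2^{-1500m/k}$.

Finally let $1000<k\le m$. Choose $J\ge0$ so that $a=m/2^J$ lies in $(k/10,k/5]$, and put $b=2a$. Then $a>100$, $2^J<10m/k$ and $2b+1\le k$. Choose the $2^J$ leaves by a random partition, so that each element moves down from the root by fair coin tosses.

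Fix an $m$-set $G$. Say that an internal node holding $g$ elements of $G$ \emph{splits well} if each child receives at most $g/2+\sqrt g$ of them. By Chebyshev's inequality, this has probability at least $3/4$, whatever happened at the nodes exposed earlier in a top-down order. So all internal nodes split well with probability at least $(3/4)^{2^J}$.

In that event, a node of height $j$ holds at most $y+10\sqrt y$ elements of $G$, where $y=2^ja$. This is clear at the root. If it holds at some node, then $g\le y+10\sqrt y\le2y$, and each child holds at most
\[
y/2+(5+\sqrt2)\sqrt y\le y/2+10\sqrt{y/2}
\]
elements. In particular each leaf holds at most $a+10\sqrt a\le b$ elements, so $G$ is light.

Apply Proposition~\ref{prop:tree} to the random leaves, and keep only the members of size $m$. Each $m$-set is a member with probability at least $2^{-(C_1+1)2^J}\ge2^{-10(C_1+1)m/k}$. Every $(m+1)$-set has a certificate of size at most $2b+1\le k$ with slack $0$. Fact~\ref{fact:cnf} now gives the formula.
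\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound follows from Proposition~\ref{prop:random} by linearity of expectation.

For the upper bound, first note that $S(n',s,k)\le k^s$ for all $0\le s\le n'$. Indeed, if $s\ge1$, an $s$-threshold $k$-CNF has a clause falsified by the all-zero assignment. Every solution sets one of the at most $k$ variables of this clause to $1$, and each such choice leaves an $(s-1)$-threshold formula.

Now let $0\le s\le t$. In a $t$-threshold $k$-CNF, set $t-s$ uniformly chosen variables to $1$. The result is an $s$-threshold $k$-CNF on $m+s$ variables. Completing the restriction by a uniform weight-$s$ assignment gives a uniform weight-$t$ assignment. Hence
\begin{equation}\label{eq:restrict}
\frac{S(n,t,k)}{\binom nt}\le\frac{S(m+s,s,k)}{\binom{m+s}{s}}\le\frac{k^s}{\binom{m+s}{s}}.
\end{equation}
Take $s=\lfloor m/(2k)\rfloor$, which is at most $t$ when $t\ge n/k$. If $s=0$ there is nothing to prove. Otherwise $\binom{m+s}{s}\ge(m/s)^s\ge(2k)^s$, so the right side is at most $2^{-s}$.
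\end{proof}

\begin{remark}
The first inequality of \eqref{eq:restrict} also sharpens \eqref{eq:source} for every $t>n/2$. Taking $s=m$ and applying \eqref{eq:source} on $2m$ variables gives
\[
S(n,t,3)\le6^{m/2}\prod_{j=m+1}^{t}\Bigl(1+\frac mj\Bigr)<6^{m/2}\,2^{t-m}=2^t(3/2)^{(n-t)/2}.
\]
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:circuit}]
Each CNF in a circuit for $\Thr_{n,t}$ is $t$-threshold, so at least $\binom nt/S(n,t,k)$ of them are needed. This gives the lower bound. The upper bound follows from Proposition~\ref{prop:random} and Fact~\ref{fact:cover}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:turan}]
Take a formula attaining $S^+(n,n-m,k)$. Declare a $k$-set to be an edge if it contains no clause. The zero set of each accepted weight-$(n-m)$ assignment spans a copy of $K_m^{(k)}$. Every $(m+1)$-set contains a clause, and hence a $k$-set that is not an edge.
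\end{proof}

\subsection{Unbounded bottom fan-in}

To bound the total number of gates we must also count clauses. This is where we use the shape of thin sets, and not only their size.

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
Put $b=\lceil\sqrt n\rceil$, and choose $J$ with $\sqrt n\le2^J<2\sqrt n$. Partition the variables into $2^J$ leaves of size at most $b$. Then every set is light. Apply Proposition~\ref{prop:tree}, keep the members of size $n-t$, and use Fact~\ref{fact:cnf}. We obtain a random monotone $t$-threshold CNF whose clauses are thin sets. It accepts each weight-$t$ assignment with probability at least $2^{-2C_1\sqrt n}$.

A set with at most $N$ elements has at most $(eN/x)^x$ subsets of size at most $x$, for any real $0<x\le N$. A node of height $j$ has at most $2^jb$ elements. So the number of thin sets is at most
\[
2^J\cdot2^b\cdot\prod_{j\ge0}\bigl(e\,2^{2j+1}\bigr)^{b/2^{j+1}}
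=2^J\cdot2^b\cdot(8e)^b\le2^{J+6b}.
\]
Thus each CNF has $2^{O(\sqrt n)}$ distinct clauses. By Fact~\ref{fact:cover}, $\Thr_{n,t}$ is the OR of $2^{O(\sqrt n)}$ such CNFs. The matching lower bound $2^{\Omega(\sqrt n)}$ for Majority holds for all depth-three circuits \cite{Has86,HJP95}.
\end{proof}

\section{Conclusions}

For every bottom fan-in, negations change the depth-three complexity of Majority by at most a polynomial. We do not know whether they change the constant in the exponent when $k\ge4$. Determining the best constant in Theorem~\ref{thm:main} is open in both models.

Our formulas are random, and an explicit construction would be of interest. It is also natural to ask whether Majority has monotone depth-$d$ circuits of size $2^{O(n^{1/(d-1)})}$ for $d\ge4$, as it does with negations \cite{LR26}. Our proof does not show this. Proposition~\ref{prop:constant} relies on listing all the zeros of one part in a clause, and we have no efficient substitute for this step in larger depth.

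\section{AI disclosure}

The proofs and the text of this paper were produced by an AI system. They have not been formally verified.

\end{document}
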